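\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{\cM}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\rig}{\mathrm{rig}}
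\newcommand{\GW}{\mathrm{GW}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\loc}{\langle \one_{h_1},\ldots,\one_{h_n}\rangle^{\cX}_g}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Rigid Curves on Compact Calabi-Yau 3-Orbifolds]{All Genus Counts of Rigid Curves on Compact Calabi-Yau 3-Orbifolds from Local Mirror Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite subgroup of $SL(3,\bC)$. We show that the non-equivariant Gromov-Witten invariants of $[\bC^3/G]$ are, up to an explicit constant, volumes of spaces of holomorphic differentials. When $G$ acts on an abelian 3-fold $A$, we prove that they give the leading coefficient in the number of actual rigid curves of each genus on the compact Calabi-Yau 3-orbifold $[A/G]$, and that the Gromov-Witten invariants of $[A/G]$ are asymptotically enumerative. In particular, the Eynard-Orantin invariants of the mirror curve of $[\bC^3/\mu_3]$ count curves of every genus on a smooth projective Calabi-Yau 3-fold.
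\end{abstract}

\keywords{Orbifold Gromov-Witten invariants, mirror symmetry, rigid curves, Hodge bundles}
\subjclass[2020]{Primary 14N35, Secondary 14J32, 14J33}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Mirror symmetry entered mathematics as a way of counting curves on compact Calabi-Yau 3-folds. What it computes, however, are Gromov-Witten invariants. These are virtual counts, to which multiple covers, contracted components and families of excess dimension all contribute. Much less is known about actual curves. Rigid curves on Calabi-Yau complete intersections have been constructed in bounded genus by Kley \cite{Kl} and in arbitrary genus by Ran \cite{Ra}, and Roan \cite{Ro} studied rational curves on quotients of abelian 3-folds. These results do not give the growth of the number of curves.

In higher genus, mirror symmetry is best understood for toric Calabi-Yau 3-orbifolds. Bouchard, Klemm, Mari\~{n}o and Pasquetti \cite{BKMP09,BKMP10} conjectured that their Gromov-Witten invariants are produced by the Eynard-Orantin recursion \cite{EO} on the mirror curve. Fang, Liu and Zong proved this for the open invariants of $[\bC^3/G]$ with $G$ abelian \cite{FLZ1}, and then in general \cite{FLZ2}; see \cite{FLYZ,CCFZ} for recent developments. The closed invariants of $[\bC^3/G]$ can therefore be computed in every genus. For $[\bC^3/\mu_3]$, the genus zero invariants with $3,6,9,12$ twisted points are
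$$
\frac13,\quad -\frac1{27},\quad \frac19,\quad -\frac{1093}{729}
$$
(see \cite{ABK,BC,CC}). Yet $[\bC^3/G]$ contains no complete curve, so it is not clear that these numbers count anything.

We show that they count curves on the compact orbifolds $[A/G]$ of Dixon-Harvey-Vafa-Witten \cite{DHVW}, where $A$ is an abelian 3-fold.

\subsection{Statement of the main results and outline of the proof}
Let $V=\bC^3$, let $G\subset SU(V)$ be a finite group, not necessarily abelian, and let $\cX=[V/G]$. Fix $g$ and $n$ with $2g-2+n>0$, and elements $h_1,\ldots,h_n\in G$ of age one. In this introduction we assume that $h_1$ fixes no nonzero vector. Put
$$
V_h=(1-h)V,\qquad k=6g-6+\sum_{j=1}^n\dim V_{h_j}.
$$

Consider pairs $(P,\eta)$, where $P$ is a $G$-cover of a smooth genus $g$ curve with local monodromies $h_j$, and $\eta$ is an equivariant $V$-valued holomorphic 1-form on $P$. The space of such pairs has dimension $k$. By the Calabi-Yau condition, so does the space in which the periods of $\eta$ lie. Thus the periods define a measure. Let $\Vol$ be the measure of the set of pairs of area at most one.

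\medskip

\paragraph{\bf Theorem \ref{thm:volume}}
{\it We have}
$$
(-1)^{g-1+n}\loc=\frac{k!}{\pi^k}\,\Vol\ \geq 0.
$$

Proposition \ref{prop:positive} gives conditions for strict positivity. For $G=\mu_3$ it holds in every genus when $n\geq 6$ and $3\mid n$.

Now suppose that $G$ preserves a lattice $\Lambda\subset V$ such that $A=V/\Lambda$ is an abelian variety, and let $\cY=[A/G]$. Areas and volumes refer to the flat K\"ahler form $\omega$. Consider genus $g$ twisted stable maps to $\cY$ with monodromies $h_1,\ldots,h_n$ and area at most $d$. Let $N^{\GW}(d)$ be their virtual number. Let $N^{\rig}(d)$ be the actual number of those which have smooth domain and no first order deformation. Define
\begin{equation}\label{eqn:kappa}
\kappa=\vol(A)^{2-2g}\prod_{j=1}^n\frac{|\det_\bC(1-h_j:V_{h_j}\to V_{h_j})|}{\vol((1-h_j)A)}.
\end{equation}
The main result of this paper is the following.

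\medskip

\paragraph{\bf Theorem \ref{thm:main}}
{\it There is $c>0$ such that $N^{\GW}(d)$ and $N^{\rig}(d)$ are both equal to}
\begin{equation}\label{eqn:main}
(-1)^{g-1+n}\loc\cdot\kappa\cdot\frac{(2\pi d)^k}{k!}+O(d^{k-c}).
\end{equation}
{\it If $2g+n\geq5$, the same formula holds for the number of rigid maps which are birational onto their images.}

\medskip

When the leading coefficient is nonzero, the rigid curves equidistribute in moduli. When $G$ is abelian, the leading coefficient is a Taylor coefficient of the Eynard-Orantin free energy of the mirror curve of $\cX$ (Corollary \ref{cor:mirror}).

The proof has four steps.
\begin{enumerate}
\item[1.] ({\em Volume formula}) Integrating out $\eta$ turns the period measure into the top Chern form of the dual of the obstruction bundle of $\cX$.
\item[2.] ({\em Period lattice}) Maps to $\cY$ correspond to pairs $(P,\eta)$ whose periods lie in a lattice. We compute the density of this lattice, which produces $\kappa$.
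\item[3.] ({\em No escape of mass}) The region in which we count lattice points is unbounded, because $P$ can degenerate. We show that its cusps contain few lattice points (Proposition \ref{prop:tail}). This is the main estimate.
\item[4.] ({\em Comparison with the virtual count}) We present the moduli space of maps as the zero locus of one section of a vector bundle. We then bound the contribution of all nodal or non-rigid maps by the number of lattice points in a set of measure zero.
\end{enumerate}

\subsection{Remarks on earlier work and on the scope of the results}
The passage between volumes and lattice point counts is modeled on the theory of flat surfaces \cite{Th,EsO}, where volumes have also been identified with Chern numbers \cite{KN,Sa}. The inequality in Theorem \ref{thm:volume} also follows from the semipositivity of Hodge bundles, and may be known to experts. The density computation in Step 2 is a version of Witten's relation between torsion and symplectic volume \cite{Wi}.

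The principle that special points are distributed according to a top Chern form is not new. It appears in the work of Kudla-Millson \cite{KM} and Douglas-Shiffman-Zelditch \cite{DSZ}, and in our setting it is suggested by Poisson summation of the twist field correlators of \cite{DFMS,HV}. Density theorems for curves with non-simple Jacobians are due to Colombo-Pirola \cite{CP}, and virtual counts on abelian 3-folds are studied in \cite{BOPY}.

The closest earlier theorem is due to Tayou and Tholozan \cite{TT}. They prove that typical Hodge loci equidistribute over relatively compact subsets of the base, and they also use o-minimality. For weight two variations they conjecture a global count over a quasi-projective base; Tayou \cite{Ta} had proved this for variations of K3 type over curves. Here we need a global count over a base of dimension $3g-3+n$, with its exact constant, together with control of the excess contributions.

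Theorem \ref{thm:main} falls short of full mirror symmetry for $\cY$. It gives the leading term for fixed $g$ and $n$, and does not compute the invariant of an individual curve class. The method uses the flat structure of $\cY$, and does not apply to the quintic.

\subsection{Overview of the paper}
Section \ref{sec:geometry} introduces the moduli spaces and the invariants. Section \ref{sec:volume} proves the volume formula and the positivity criterion. Section \ref{sec:lattice} computes the density of the period lattice. Section \ref{sec:boundary} counts lattice points near the boundary of the moduli space. Section \ref{sec:count} counts rigid curves, compares with the virtual count, and proves Theorem \ref{thm:main}.

\section{Local and compact Calabi-Yau 3-orbifolds}\label{sec:geometry}

\subsection{The local geometry}
Let $\langle\ ,\ \rangle$ be the Hermitian product on $V$, antilinear in the first variable, and let $\omega=\Im\langle\ ,\ \rangle$. Write the eigenvalues of $h\in G$ as $e^{2\pi\ii c_i(h)}$ with $c_i(h)\in[0,1)$, so that $\age(h)=c_1(h)+c_2(h)+c_3(h)$. When $G$ is abelian, we take it to be diagonal and let $i$ refer to the $i$-th coordinate. The space $V_h$ is the orthogonal complement of the fixed space $V^h$. We call $h$ {\em isolated} if $V^h=0$.

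Fix $h_1,\ldots,h_n$ of age one, and put $D=3g-3+n$. Let $\Mbar$ be the moduli stack of genus $g$ twisted stable maps to $\mathcal{B}G$ with these monodromies. A point $b\in\Mbar$ is a stable curve $(C,x_1,\ldots,x_n)$ together with an admissible $G$-cover $q:P\to C$, possibly disconnected. At some point over $x_j$ the stabilizer is generated by $h_j$, which rotates the tangent line by $2\pi/\mathrm{ord}(h_j)$. The stack $\Mbar$ is smooth and proper of dimension $D$, and its coarse space is projective \cite{ACV}. Let $\cM\subset\Mbar$ be the locus of smooth curves, and let $\pi:\cP\to\Mbar$ be the universal cover.

We always assume:
\begin{equation}\label{eqn:C}
\text{no nonzero vector of $V$ is fixed by a conjugate of $h_j$ for every $j$.}
\end{equation}
This holds if $h_1$ is isolated. Let $H\subset G$ be the stabilizer of a connected component $P^\circ$ of $P$. By \eqref{eqn:C},
$$
H^0(P,\cO_P\otimes V)^G=V^H=0.
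$$
Hence $\bE:=(R^1\pi_*\cO_\cP\otimes V)^G$ is a vector bundle on $\Mbar$.

For $b\in\cM$, put $x=x_1+\cdots+x_n$ and $\cV=(q_*\cO_P\otimes V)^G$. The natural map $\det\cV\to\cO_C$ vanishes to order $\age(h_j)$ at $x_j$ and nowhere else. Therefore
\begin{equation}\label{eqn:det}
\det\cV=\cO_C(-x),
\end{equation}
and $\bE_b=H^1(C,\cV)$ has dimension $D$ by Riemann-Roch. Every twisted stable map to $\cX$ with the given monodromies factors through $\mathcal{B}G$, and
\begin{equation}\label{eqn:local}
\loc=\int_{\Mbar}c_D(\bE).
\end{equation}
For degree reasons, this is also the equivariant invariant for any choice of torus weights.

\subsection{The compact geometry}\label{sec:compact}
Let $A=V/\Lambda$ and $\cY=[A/G]$ be as in the introduction. Whenever $\cY$ is involved, we assume that $h_1$ is isolated; in particular $k>0$. Let $\cK$ be the moduli stack of genus $g$ twisted stable maps to $\cY$ with monodromies $h_1,\ldots,h_n$, in all degrees \cite{AGV}.

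A point of $\cK$ is a cover $P\to C$ together with an equivariant map $f:P\to A$. Its {\em area} is $|G|^{-1}\int_Pf^*\omega$. A rational component of $C$ with at most two special points would be covered by rational curves, which $f$ must contract. So $C$ is stable, and there is a morphism $\cK\to\Mbar$. The part of $\cK$ with bounded area is proper, and its virtual dimension is zero.

\begin{definition}
A point of $\cK$ is {\em rigid} if $C$ is smooth and the tangent space of $\cK$ at this point is zero. For a curve class $\beta$, let $N_\beta^{\GW}$ be the degree of $[\cK]^\vir$ in class $\beta$. Let $N^\rig_\beta$ be the sum of $1/|\Aut|$ over the rigid maps in class $\beta$. The numbers $N^{\GW}(d)$ and $N^\rig(d)$ are the sums over all $\beta$ of area at most $d$.
\end{definition}

\section{Local Gromov-Witten invariants as volumes}\label{sec:volume}

\subsection{The period map}
Let $\bH$ be the local system on $\cM$ with fiber $H^1(P,V)^G=H^1(P^\circ,V)^H$. For any unitary representation $E$ of $H$ with $E^H=0$, counting Euler characteristics gives
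\begin{equation}\label{eqn:dim}
\dim H^1(P^\circ,E)^H=(2g-2)\dim E+\sum_j\mathrm{codim}\,E^{h_j},
\end{equation}
where the $h_j$ are conjugated so as to be the local monodromies of $P^\circ$. In particular, $\bH$ has rank $k$. There is an exact sequence
$$
0\to\bF\to\bH\otimes\cO_\cM\to\bE\to0,\qquad \bF_b=H^0(P,K_P\otimes V)^G.
$$
In orthonormal coordinates on $V$, define
$$
Q(\rho)=\frac{1}{|G|}\int_P\frac{\ii}{2}\sum_{i=1}^3\rho_i\wedge\bar\rho_i.
$$
This is a flat nondegenerate Hermitian form on $\bH$. It is positive on $\bF$ and negative on $\bF^\perp$, and $-Q|_{\bF^\perp}$ is the Hodge metric on $\bE$. For an equivariant map $f:P\to A$, the number $Q(df)$ is its area. Let $m$ be the Lebesgue measure on $\bH_b$ which is standard in coordinates where $Q=\sum\pm|z_a|^2$.

A local flat trivialization of $\bH$ gives a holomorphic map
$$
\Per:\mathrm{Tot}(\bF)\to\bH_b,\qquad (P,\eta)\mapsto[\eta],
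$$
between spaces of dimension $k$. The measure $\Per^*m$, obtained by pulling back the volume form, does not depend on the trivialization. For $W\subset\cM$, let $\Vol(W)$ be the orbifold measure of
$$
\{(b,\eta):b\in W,\ \eta\in\bF_b,\ Q(\eta)\leq1\},
$$
and put $\Vol=\Vol(\cM)$.

A flat local section $\rho$ of $\bH$ projects to a holomorphic section $\sigma_\rho$ of $\bE$, which vanishes at $b$ exactly when $\rho\in\bF_b$. A form $\eta\in\bF_b$ defines a map $T_C(-x)\to\cV$. We denote its cokernel by $\cN_\eta$.

\begin{lemma}\label{lem:differential}
Let $0\neq\eta\in\bF_b$ and $\rho=[\eta]$. The following are equivalent:
\begin{enumerate}
\item $\Per$ is a local isomorphism at $(b,\eta)$;
\item $b$ is a nondegenerate zero of $\sigma_\rho$;
\item $H^0(C,\cN_\eta)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conditions (1) and (2) both say that $d\sigma_\rho:H^1(C,T_C(-x))\to H^1(C,\cV)$ is an isomorphism. By Griffiths' formula for the derivative of a period map, $d\sigma_\rho$ is the cup product with $\pm\eta$. Since $H^0(C,\cV)=0$, its kernel is $H^0(C,\cN_\eta)$.
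\end{proof}

\subsection{The volume formula}
Let $\mu$ be the top Chern form of $\bE^\vee$ on $\cM$ for the Hodge metric.

\begin{proposition}\label{prop:fiber}
For every measurable $W\subset\cM$, we have $\displaystyle\Vol(W)=\frac{\pi^k}{k!}\int_W\mu$.
\end{proposition}
\begin{proof}
Fix $b$ and put $p=k-D$. Choose coordinates $(v,w)\in\bC^p\times\bC^D$ on $\bH_b$ with $Q=|v|^2-|w|^2$ and $\bF_b=\{w=0\}$. Near $b$, the bundle $\bF$ is the graph $w=Zv$ of a holomorphic matrix $Z$ with $Z(b)=0$. The functionals $w_a-(Zv)_a$ form a holomorphic frame of $\bE^\vee$ with Gram matrix $1-ZZ^*$. So at $b$,
$$
\mu=\det\Big(\frac{\ii}{2\pi}\sum_l dZ_{al}\wedge d\bar Z_{a'l}\Big)_{1\leq a,a'\leq D}.
$$
Along the fiber over $b$ we have $\Per^*m=\Psi(v)\wedge dm(v)$, where
$$
\Psi(v)=\bigwedge_{a=1}^D\frac{\ii}{2}(dZ\,v)_a\wedge\overline{(dZ\,v)_a}.
$$
Since $\Psi$ is homogeneous of degree $2D$ in $v$,
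$$
\int_{|v|\leq1}\Psi(v)\,dm(v)=\frac{1}{k!}\int_{\bC^p}\Psi(v)e^{-|v|^2}dm(v).
$$
By Wick's formula, the last integral is $\pi^p$ times a sum over the matchings of the $D$ factors $v$ with the $D$ factors $\bar v$. Reordering the 1-forms $d\bar Z$ gives each matching the sign of the corresponding permutation. The sum is therefore a determinant, and it equals $\pi^D\mu$.
\end{proof}

\begin{theorem}[Volume formula]\label{thm:volume}
Under the assumption \eqref{eqn:C},
$$
(-1)^{g-1+n}\loc=\int_\cM\mu=\frac{k!}{\pi^k}\Vol\geq0.
$$
\end{theorem}
\begin{proof}
Choose a generically finite surjection $B\to\Mbar$ from a smooth projective scheme, with the following two properties. The boundary is a simple normal crossing divisor, and the Jacobians of the curves $P$ define a morphism to a smooth toroidal compactification of a Siegel modular variety.

On $B$, the bundle $\pi_*\omega_\pi$ is the pullback of the canonical extension of the Hodge bundle \cite{FC}. The Hodge metric on that extension is good in Mumford's sense \cite[Theorem 3.1]{Mu}. Goodness is inherited by the pullback, and then by the orthogonal holomorphic summand $\bE^\vee$ of $\pi_*\omega_\pi\otimes V^\vee$. The Chern forms of a good metric are integrable and represent the Chern classes of the extension \cite[Theorem 1.4]{Mu}. Hence
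$$
\int_\cM\mu=\int_{\Mbar}c_D(\bE^\vee).
$$
Since $(-1)^D=(-1)^{g-1+n}$, the theorem follows from \eqref{eqn:local} and Proposition \ref{prop:fiber}.
\end{proof}

\subsection{Strict positivity}

\begin{proposition}\label{prop:positive}
Suppose that every $h_j$ is isolated, and that one of the following holds:
\begin{enumerate}
\item $G$ is abelian and $\sum_jc_i(h_j)\geq2$ for $i=1,2,3$;
\item $\sum_j\min_ic_i(h_j)>g$.
\end{enumerate}
Then $\mu$ is strictly positive at every point of $\cM$. In particular, $\loc\neq0$ if $\cM$ is nonempty.
\end{proposition}
\begin{proof}
Fix $b\in\cM$. By Lemma \ref{lem:differential} and the proof of Proposition \ref{prop:fiber}, it suffices to find a nonzero $\eta\in\bF_b$ with $H^0(\cN_\eta)=0$. The residues of an equivariant logarithmic form lie in the fixed spaces of the stabilizers, which are zero. So $\bF_b=\mathrm{Hom}(T_C(-x),\cV)$.

Let $\cN_1$ be a general line bundle of degree $g-1$, let $\cN_2=K_C\otimes\cN_1^{-1}$, and put $\cN=\cN_1\oplus\cN_2$. Then $H^0(\cN)=0$. We claim that $\cV^\vee\otimes\cN$ is globally generated.

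In case (1), $\cV$ is a sum of three line bundles of degrees $-\sum_jc_i(h_j)$. So $\cV^\vee\otimes\cN$ is a sum of line bundles, each of which is general of degree at least $g+1$. Such a line bundle has no base point.

In case (2), suppose that global generation fails. Serre duality then gives a nonzero map $\cL\to\cV$ from a line bundle of degree $-g$. The induced map $q^*\cL\to\cO_P\otimes V$ vanishes to order at least $\mathrm{ord}(h_j)\min_ic_i(h_j)$ at each point over $x_j$. Hence $\deg\cL\leq-\sum_j\min_ic_i(h_j)<-g$, a contradiction.

The $2\times3$ matrices of rank less than two have codimension two. So a general map $\cV\to\cN$ is surjective. By \eqref{eqn:det} its kernel is $T_C(-x)$, and the inclusion of the kernel is the required $\eta$.
\end{proof}

\section{The period lattice}\label{sec:lattice}

\subsection{Maps to $\cY$ as lattice points}
Fix $b\in\cM$. Let $\Pi$ be the orbifold fundamental group of $[P/G]$. It acts on the universal cover $\widetilde P$ of $P^\circ$, and on $\Lambda$ through $H$. Put
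$$
\Gamma=H^1(\Pi,\Lambda),\qquad \bH_\bZ=H^1(P,\Lambda)^G.
$$
The map $\Gamma\to H^1(\Pi,V)=\bH_b$ has finite kernel, and its image has finite index in the lattice $\bH_\bZ$.

An equivariant holomorphic map $P\to A$ lifts to a holomorphic map $\varphi:\widetilde P\to V$ satisfying
\begin{equation}\label{eqn:developing}
\varphi(\gamma z)=\gamma\varphi(z)+u(\gamma),\qquad\gamma\in\Pi,
\end{equation}
for some cocycle $u:\Pi\to\Lambda$. The lift is unique up to translation by $\Lambda$. Conversely, given $u$, a holomorphic solution of \eqref{eqn:developing} exists exactly when the class of $u$ lies in $\bF_b$. It is then unique, because $V^H=0$. Thus
\begin{equation}\label{eqn:bijection}
\{\text{equivariant holomorphic maps }P\to A\}=\{\text{elements of $\Gamma$ with image in }\bF_b\}.
\end{equation}
Let $\delta$ be the density of $\Gamma$, that is, the order of the kernel of $\Gamma\to\bH_b$ divided by the $m$-covolume of the image.

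\subsection{The density}

\begin{proposition}\label{prop:density}
We have $\delta=2^k\kappa$, where $\kappa$ is defined by \eqref{eqn:kappa}.
\end{proposition}
\begin{proof}
The group $\Pi$ has generators $\sa_i,\sbb_i$ ($1\leq i\leq g$) and $\scc_j$ ($1\leq j\leq n$), with relations $\scc_j^{\mathrm{ord}(h_j)}=1$ and
$$
\gamma_1\gamma_2\cdots\gamma_{4g+n}:=\prod_i\sa_i\sbb_i\sa_i^{-1}\sbb_i^{-1}\prod_j\scc_j=1.
$$
Conjugating the $h_j$ does not change $\kappa$, so we may assume that $\scc_j$ acts as $h_j$.

An element $u$ of $C^1=V^{2g}\oplus\bigoplus_jV_{h_j}$ prescribes the values on the generators of a cocycle on the free group. Put
$$
e_t(u)=\gamma_1\cdots\gamma_{t-1}u(\gamma_t),\qquad d^1u=\sum_te_t(u),\qquad (d^0v)(\gamma)=\gamma v-v.
$$
Then $\bH_b$ is the middle cohomology of
$$
V\xrightarrow{\ d^0\ }C^1\xrightarrow{\ d^1\ }V,
$$
and $\Gamma$ is the middle cohomology of the subcomplex of $\Lambda$-valued cochains. The map $d^0$ is injective. Since $h_1$ is isolated, $d^1$ is surjective on $\Lambda$-valued cochains.

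The Euclidean measures on the three terms induce a measure $m'$ on $\bH_b$. The three lattices have covolumes $\vol(A)$, $\vol(A)^{2g}\prod_j\vol((1-h_j)A)$ and $\vol(A)$. So the density of $\Gamma$ with respect to $m'$ is
$$
\vol(A)^{2-2g}\prod_j\vol((1-h_j)A)^{-1}.
$$
It remains to show that
\begin{equation}\label{eqn:torsion}
m'=2^k\Delta\,m,\qquad\text{where }\Delta=\prod_j|{\det}_\bC(1-h_j|_{V_{h_j}})|.
\end{equation}

Define a sesquilinear form on $C^1$ by
\begin{align*}
S(u,u')={}&\sum_{s<t}\langle e_s(u),e_t(u')\rangle+\sum_i\big(\langle u(\sa_i),u'(\sa_i)\rangle+\langle u(\sbb_i),u'(\sbb_i)\rangle\big)\\
&+\sum_j\langle(1-h_j)^{-1}u(\scc_j),u'(\scc_j)\rangle .
\end{align*}
We compute $|\det S|$ in two ways.

First, $S$ is block triangular, with one block for each handle and one for each $\scc_j$. The blocks of the $\scc_j$ together contribute $\Delta^{-1}$. The four vectors $e_t$ of a handle have the form $e,e',-Xe,-Ye'$, with $X$ and $Y$ unitary. In the coordinates $(e,e')$, the block of the handle is
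$$
\begin{pmatrix}1-X&1-Y+X^{-1}Y\\-X&1-Y\end{pmatrix}.
$$
Subtract the second row from the first, and then add $X$ times the new first row to the second. The result is unipotent. Hence $|\det S|=\Delta^{-1}$.

Second, the identity $(1-h)^{-1}+(1-h^{-1})^{-1}=1$ on $V_h$ gives
\begin{equation}\label{eqn:S1}
S(u,u')+\overline{S(u',u)}=\langle d^1u,d^1u'\rangle .
\end{equation}
For $u=d^0v$ we have $\sum_{s<t}e_s(u)=\gamma_1\cdots\gamma_{t-1}v-v$. The first sum in $S(d^0v,u')$ is therefore
$$
-\langle v,d^1u'\rangle+\sum_t\langle v,u'(\gamma_t)\rangle .
$$
The second term is cancelled by the other two sums in $S$; for the handles, use $u'(\gamma^{-1})=-\gamma^{-1}u'(\gamma)$. Thus
\begin{equation}\label{eqn:S2}
S(d^0v,u')=-\langle v,d^1u'\rangle .
\end{equation}
By \eqref{eqn:S1} and \eqref{eqn:S2}, $S$ induces a skew-Hermitian form on $\bH_b$. In a splitting $C^1\cong V\oplus\bH_b\oplus V$ adapted to $d^0$ and $d^1$, the matrix of $S$ is anti-triangular, with corner blocks $\pm1$. So the induced form has determinant of modulus $\Delta^{-1}$ with respect to $m'$.

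Finally, we identify the induced form. For a cocycle $u$, we have $Q(u)=\int\varphi^*\omega$, where $\varphi$ is any piecewise smooth solution of \eqref{eqn:developing} and the integral is over a fundamental polygon. We choose $\varphi$ to be linear on the sides. The sides then map to the vectors $e_t(u)$, except that the side belonging to $\scc_j$ is broken at the fixed point $(1-h_j)^{-1}u(\scc_j)$, transported by the preceding letters. Stokes' theorem gives
$$
\pm2Q(u)=\sum_{s<t}\omega(e_s(u),e_t(u))+\sum_j\omega\big((1-h_j)^{-1}u(\scc_j),u(\scc_j)\big)=\Im S(u,u).
$$
So the induced form is $\pm2\ii\,Q$. Hence $|\det Q|=2^{-k}\Delta^{-1}$ with respect to $m'$, which is \eqref{eqn:torsion}.
\end{proof}

\section{Lattice points near the boundary}\label{sec:boundary}

\subsection{Degenerating period matrices}\label{sec:chart}
Fix $b_0\in\Mbar$. Take an orbifold chart at $b_0$ with coordinates $t_1,\ldots,t_D$, where $t_1,\ldots,t_e$ smooth the $G$-orbits of nodes of $P$. Let $U$ be a small closed polydisc in this chart, and put
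$$
\Sigma=\{(t,\theta)\in U\times[0,2\pi]^e:t_i=|t_i|\exp(\ii\theta_i)\text{ for }i\leq e\}.
$$
Where $t_i\neq0$, define
$$
z_i=\frac{\theta_i}{2\pi}+\ii\,y_i,\qquad y_i=-\frac{\log|t_i|}{2\pi}.
$$
Over the smooth curves in $\Sigma$, our local systems are constant. In this section, $\bH$ and $\bH_\bZ$ denote their fibers, and $|\cdot|$ is a fixed norm.

Choose a symplectic basis of $H_1(P,\bZ)$ such that the vanishing cycles lie in the span of the $A$-cycles. We use the following classical facts \cite[Chapter III]{Fa}, \cite{FC}. The normalized differentials extend to a frame of $\pi_*\omega_\pi$ near $U$, and the period matrix is
$$
\Omega=\Omega_0(t)+\sum_{i=1}^ez_iM_i.
$$
Here $\Omega_0$ is holomorphic near $U$, and $M_i$ is the integral positive semidefinite matrix given by the sum of the squares of the vanishing cycles in the $i$-th orbit. Moreover, $\Im\Omega_0(0)$ is positive definite on $\bigcap_i\ker M_i$.

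Write $\rho\in\bH$ as $(\xi,\xi')$, its $A$-periods and $B$-periods. The bilinear relation reads $|G|\,Q(\rho)=\Im\langle\xi,\xi'\rangle$. The operators
$$
L_i(\xi,\xi')=(0,M_i\xi)
$$
are, up to sign, the logarithms of the local monodromies. They are complex linear, preserve $\bH$ and $\bH_\bZ$, are skew-adjoint for $Q$, and satisfy $L_iL_j=0$.

The class $\rho$ comes from the nodal curve over $t$ exactly when $L_i\rho=0$ for all $i\leq e$ with $t_i=0$. Let $\Sigma_\rho\subset\Sigma$ be the set where this holds. On $\Sigma_\rho$, in the frame dual to the normalized differentials, we have
\begin{equation}\label{eqn:section}
\sigma_\rho=\xi'-\Omega_0(t)\xi-\sum_{i:\,L_i\rho\neq0}z_iM_i\xi .
\end{equation}

The function \eqref{eqn:section} of $(\rho,t,\theta)$ is definable in the o-minimal structure $\bR_{\mathrm{an},\exp}$. We use three properties of a definable family of subsets of $\bR^N$.
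\begin{enumerate}
\item[(O1)] The finite members have bounded cardinality \cite{DM}.
\item[(O2)] The members of dimension at most $r$ which lie in a fixed ball have bounded $r$-dimensional volume \cite{YC}.
\item[(O3)] Fix a lattice in $\bR^N$. For a member contained in a ball of radius $T\geq1$, the number of lattice points equals the volume divided by the covolume, up to $O(T^{N-1})$ \cite[Theorem 1.3]{BW}.
\end{enumerate}

\subsection{No escape of mass}
We write $X\ll Y$ if $X\leq CY$ for a constant $C$ depending only on the chart.

\begin{proposition}\label{prop:tail}
Let $U$ be sufficiently small. There is $\lambda>0$ such that for all $R,T\geq1$,
$$
\#\{\rho\in\bH_\bZ:\ \sigma_\rho\text{ has a zero on }\Sigma_\rho,\ Q(\rho)\leq R^2,\ |\rho|>TR\}\ll T^{-\lambda}R^{2k}.
$$
\end{proposition}
\begin{proof}
1. {\it The shape of $\rho$.} Suppose that $\sigma_\rho(t,\theta)=0$ and $Q(\rho)\leq R^2$. In this step and the next, $i$ runs over the indices with $L_i\rho\neq0$. Since $U$ is small, all the $y_i$ are large, and
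$$
|G|\,Q(\rho)=\langle\xi,\Im\Omega_0(t)\xi\rangle+\sum_iy_i\langle\xi,M_i\xi\rangle\gg|\xi|^2+\sum_iy_i|L_i\rho|^2.
$$
Together with \eqref{eqn:section}, this gives
\begin{equation}\label{eqn:shape}
\rho=\rho_0+\sum_iy_i\ii\,L_i\rho,\qquad|\rho_0|\ll R,\qquad0\leq y_i\ll\frac{R^2}{|L_i\rho|^2}.
\end{equation}
If all the operators $L_i$ vanish on $\bH$, then $|\rho|\ll R$ and we are done. So we may assume that $e\geq1$.

\smallskip
2. {\it Counting in one coset.} The subspace $K=\bigcap_{i=1}^e\ker L_i$ is rational and contains the images of the $L_i$. Let $r$ be the real dimension of $\bH/K$. The class $\bar\rho\in\bH/K$ lies in a fixed lattice, satisfies $|\bar\rho|\ll R$, and determines all the vectors $L_i\rho$.

Fix $\bar\rho$. By \eqref{eqn:shape}, $\rho$ lies within distance $O(R)$ of a Minkowski sum of segments, with directions $\ii L_i\rho$ and lengths $O(R^2/|L_i\rho|)$. Apply Steiner's formula for the volume of a neighborhood of this sum, in the affine space $\rho+K$. It shows that the number of possible $\rho$ is
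\begin{equation}\label{eqn:weight}
\ll R^{2k-r}\sum_J\prod_{i\in J}\frac{R}{|L_i\rho|}.
\end{equation}
Here $J$ runs over the sets of indices, including the empty set, for which $\{L_i\rho\}_{i\in J}$ is linearly independent over $\bR$.

\smallskip
3. {\it A codimension bound.} We claim that for any such nonempty $J$,
\begin{equation}\label{eqn:codim}
\mathrm{codim}_\bR\bigcap_{i\in J}\ker L_i\geq|J|+1.
\end{equation}
Since the $L_i$ are skew-adjoint, the complex subspace $I=\sum_{i\in J}L_i\bH$ is the $Q$-orthogonal complement of $\bigcap_{i\in J}\ker L_i$. So the left hand side of \eqref{eqn:codim} is $\dim_\bR I$. The real functional $\Re Q(\rho,\cdot)$ kills every $L_i\rho$, again by skew-adjointness. It does not vanish on $I$, because $\rho\notin\bigcap_{i\in J}\ker L_i$. This proves \eqref{eqn:codim}.

\smallskip
4. {\it Summing over the cosets.} Let $J=\{i_1,\ldots,i_s\}$ be nonempty. We group the classes $\bar\rho$ dyadically, ordering $J$ so that
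$$
Ru_l\leq|L_{i_l}\rho|<2Ru_l,\qquad u_1\leq\cdots\leq u_s,
$$
where the $u_l$ are powers of two. Then $u_s\ll1$. Also $Ru_1\gg1$, because $L_{i_1}\rho$ is a nonzero lattice vector.

Let $a_1+\cdots+a_l$ be the real codimension of $\ker L_{i_1}\cap\cdots\cap\ker L_{i_l}$. The classes $\bar\rho$ in one group lie in a box whose sides are all $\gg1$, and whose volume is $\ll R^r\prod_lu_l^{a_l}$. By \eqref{eqn:codim}, every partial sum of the numbers $a_l-1$ is at least one. So this group contributes
$$
\ll R^{2k}\prod_{l=1}^su_l^{a_l-1}\ll R^{2k}\cdot\frac{u_1}{u_2}\cdots\frac{u_{s-1}}{u_s}\cdot u_s=R^{2k}u_1
$$
to the sum of the $J$-th term of \eqref{eqn:weight} over $\bar\rho$. There are $\ll(1+|\log u_1|)^e$ groups with a given $u_1$. Hence the terms with $u_1\leq T^{-1/e}$ contribute $\ll T^{-1/(2e)}R^{2k}$ in total.

In each remaining term, including those with $J$ empty, the product in \eqref{eqn:weight} is $\ll T$. This proves the proposition for bounded $T$. For large $T$, the condition $|\rho|>TR$ and \eqref{eqn:shape} force $0<|L_i\rho|\ll R/T$ for some $i$. The kernel of a nonzero $L_i$ has real codimension at least two, so there are $\ll T^{-2}R^r$ such classes $\bar\rho$. The remaining terms therefore contribute $\ll T^{-1}R^{2k}$.
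\end{proof}

\begin{corollary}\label{cor:cone}
Let $Y\subset\bH$ be a definable cone such that $\sigma_\rho$ has a zero on $\Sigma_\rho$ for every $\rho\in Y$. Let $\Gamma'\subset\bH_\bZ$ have finite index. Then for some $c>0$,
$$
\#\{\rho\in\Gamma'\cap Y:Q(\rho)\leq d\}=\frac{m(Y\cap\{Q\leq1\})}{m(\bH/\Gamma')}\,d^k+O(d^{k-c}).
$$
\end{corollary}
\begin{proof}
Put $R=\sqrt d$. By (O3), the number of these points with $|\rho|\leq TR$ is
$$
\frac{m(Y\cap\{Q\leq1,\ |\rho|\leq T\})}{m(\bH/\Gamma')}\,R^{2k}+O((TR)^{2k-1}).
$$
Subtract this estimate for two values of $T$, let $R\to\infty$, and use Proposition \ref{prop:tail}. We obtain
$$
m(Y\cap\{Q\leq1,\ |\rho|>T\})=O(T^{-\lambda}).
$$
So the total error is $O((TR)^{2k-1}+T^{-\lambda}R^{2k})$. Now take $T=R^{1/(4k)}$.
\end{proof}

\section{Curves on the compact orbifold}\label{sec:count}

We cover $\Mbar$ by finitely many charts as in Section \ref{sec:chart}, small enough for Proposition \ref{prop:tail}. The exponent $c>0$ may decrease from one statement to the next.

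\subsection{The moduli space as a zero locus}
Let $\cT\to\Mbar$ be the \'etal\'e space of the sheaf $(R^1\pi_*\Lambda)^G$ in the analytic topology. The first cohomology of a nodal curve injects into that of every nearby curve, so $\cT$ is Hausdorff. It is a complex orbifold of dimension $D$, \'etale over $\Mbar$.

The inclusion $\Lambda\to\cO_\cP\otimes V$ defines a holomorphic section $\sigma$ of the pullback of $\bE$ to $\cT$. Let $Z(\sigma)$ be its zero space. In a chart,
\begin{equation}\label{eqn:pieces}
\Sigma\times_{\Mbar}\cT=\coprod_{\rho\in\bH_\bZ}\Sigma_\rho,
\end{equation}
and $\sigma$ restricts to $\sigma_\rho$ on $\Sigma_\rho$.

\begin{lemma}\label{lem:zero}
The morphism $\cK\to\Mbar$ factors through a finite \'etale map $\cK\to Z(\sigma)$ of bounded degree. Let $Z$ be a connected component of $\cK$, with image $Z'$. Then $\deg[Z]^\vir$ is the degree of $Z\to Z'$ times the Euler number of $\bE$ localized by $\sigma$ at $Z'$.
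\end{lemma}
\begin{proof}
Apply $R\pi_*$, over an arbitrary analytic base, to the exponential sequence
$$
0\to\Lambda\to\cO_\cP\otimes V\to\cO_\cP(A)\to0.
$$
It shows that the space of all maps $P\to A$ with $G$-invariant period class is a torsor over $Z(\sigma)$ under the translation group $A^{\pi_0(P)}$. The stack $\cK$ is the fixed locus of $G$ in this torsor. It is therefore smooth and proper over $Z(\sigma)$. Its fibers are empty or are torsors under the finite group $A^H$. This proves the first assertion.

The stack $\Mbar$ is \'etale over the stack of twisted curves. So the obstruction theory of $\cK$ may be taken relative to $\Mbar$, and it is then $\bE^\vee[1]$. By \cite{BF} and \cite[Proposition 6.1]{Fu},
$$
[Z]^\vir=\{c(\bE)\cap s(C_{Z/\Mbar})\}_0 .
$$
The cone $C_{Z/\Mbar}$ is the pullback of the normal cone of $Z'$ in $\cT$. The same expression for that cone is the localized Euler class \cite[Sections 14.1 and 19.2]{Fu}.
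\end{proof}

In particular, a map is rigid exactly when it lies over a nondegenerate zero of $\sigma$ above $\cM$.

\subsection{Counting rigid maps}
For a subanalytic subset $W$ of the coarse space of $\Mbar$, let $N^\rig(d,W)$ be the part of $N^\rig(d)$ which lies over $W$.

\begin{proposition}\label{prop:rigid}
We have
$$
N^\rig(d,W)=\kappa\,\frac{(2\pi d)^k}{k!}\int_{W\cap\cM}\mu+O(d^{k-c}).
$$
\end{proposition}
\begin{proof}
Both sides are additive in $W$. So we may assume that $W$ is relatively compact in an open substack $[U^\circ/\Aut(b_0)]$, where $U^\circ$ is an invariant open subset of one of the polydiscs $U$. We work in $U^\circ$, which multiplies both sides by $|\Aut(b_0)|$. We identify the smooth curves in $U$ with the points of $\Sigma$ at which $t_i\neq0$ and $\theta_i<2\pi$ for all $i\leq e$.

Let $Y_l\subset\bH$ be the set of $\rho$ for which $\sigma_\rho$ has at least $l$ nondegenerate zeros over $W\cap\cM$. It is a definable cone, and it is empty for large $l$ by (O1). By \eqref{eqn:bijection}, the count is the sum over $l\geq1$ of the number of elements of $\Gamma$ with image in $Y_l\cap\{Q\leq d\}$. By Corollary \ref{cor:cone}, this is
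$$
\delta\,d^k\sum_{l\geq1}m(Y_l\cap\{Q\leq1\})+O(d^{k-c}).
$$
By the change of variables formula for $\Per$, the sum is $\Vol(W\cap\cM)$. Now apply Propositions \ref{prop:fiber} and \ref{prop:density}.
\end{proof}

\begin{lemma}\label{lem:birational}
Suppose that $2g+n\geq5$. The number of rigid maps of area at most $d$ for which $C\to A/G$ is not birational onto its image is $O(d^{k-c})$.
\end{lemma}
\begin{proof}
Let $f:P\to A$ be rigid. It is nonconstant, since $D>0$. Let $P'$ be the normalization of $f(P)$. Its components are permuted transitively by $G$, and they have positive genus.

{\it Case 1: the components have genus one.} Then $f(P^\circ)$ is a translate of an elliptic subgroup of $A$. So $[df]$ lies in $H^1(P^\circ,\ell)^H$ for some $H$-stable line $\ell\subset V$. This subspace has codimension $\dim H^1(P^\circ,\ell^\perp)^H$ in $\bH$.

Each $h_j$ acts nontrivially on $\ell^\perp$, because $\det h_j=1$. By \eqref{eqn:dim}, the codimension is at least $4g-4+n>0$. The $H$-stable lines form finitely many projective spaces of dimension at most two. If $\ell$ moves in one of them, then $\ell^\perp$ contains a line with the same character as $\ell$. This character is nontrivial on every $h_j$, so the codimension is then at least $2g-2+n\geq3$.

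The union of these subspaces is therefore a definable cone of measure zero. By Corollary \ref{cor:cone} and (O1), Case 1 accounts for $O(d^{k-c})$ maps.

{\it Case 2: the components have genus at least two.} The curves in $A$ fixed by a nontrivial element of $G$ are elliptic. So $P'\to C'=P'/G$ is a branched $G$-cover, and $C'$ is the normalization of the image of $C$. Let $B\subset C'$ be the branch set. Suppose that the induced map $\psi:C\to C'$ has degree at least two.

By Lemma \ref{lem:differential}, $\cN_{df}$ has no torsion. So $f$ is an immersion away from the points over $x$. It follows that $\psi(x)\subset B$, that $\psi$ is unramified over $C'\setminus B$, and that every point of $\psi^{-1}(B)$ is marked or ramified. Pullback therefore gives an injection
$$
H^0(C',K_{C'}^2(B))\to H^0(C,K_C^2(x)).
$$
The line bundle $K_C^2(x)$ has degree at least $2g+1$, so it is very ample. The injection is thus not surjective, which means that $3g(C')-3+|B|<D$.

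By Riemann-Hurwitz, $\deg\psi$, $g(C')$ and $|B|$ are bounded independently of $f$. So $(C,x)$ lies in the image of one of finitely many Hurwitz spaces of dimension less than $D$. Apply Proposition \ref{prop:rigid} to the preimage of these images.
\end{proof}

In Case 2, a birational map has $P=P'$. It therefore has no automorphisms, and it is determined by its image and the labeling of the $n$ points.

\subsection{Comparison with the virtual count}

\begin{proposition}\label{prop:virtual}
We have
$$
\sum_{\beta:\ \int_\beta\omega\leq d}\big|N^{\GW}_\beta-N^\rig_\beta\big|=O(d^{k-c}).
$$
\end{proposition}
\begin{proof}
A rigid map contributes $1/|\Aut|$ to both counts. Let $Z_1,\ldots,Z_r\subset Z(\sigma)$ be the distinct images of the other connected components of $\cK$ of area at most $d$. They are compact connected components of $Z(\sigma)$, and each of their points is a degenerate zero or lies over the boundary. By Lemma \ref{lem:zero}, it suffices to bound the sum of the absolute values of their localized Euler numbers.

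In each chart, let $Y\subset\bH$ be the set of $\rho$ for which $\sigma_\rho$ has a zero on $\Sigma_\rho$ that is degenerate or lies over the boundary. This is a definable cone. We claim that it has measure zero.

The degenerate zeros over $\cM$ give critical values of $\Per$, which form a null set by Sard's theorem. For a nodal curve $P$, the map $H^1(P,\bC)\to H^1(P,\cO_P)$ is surjective. So the classes $\rho$ for which $\sigma_\rho$ vanishes at a given boundary point form a space of complex dimension at most $k-D$. The boundary part of $\Sigma$ has real dimension less than $2D$. Hence these classes sweep out a set of real dimension less than $2k$. This proves the claim.

By Corollary \ref{cor:cone}, only $O(d^{k-c})$ of the pieces $\Sigma_\rho$ in \eqref{eqn:pieces}, taken over all charts, meet $Z_1\cup\cdots\cup Z_r$. Since $\Sigma$ is compact, the images of the pieces form a locally finite closed cover of $\cT$. So the $Z_a$ have disjoint relatively compact neighborhoods $O_a$ which meet no other pieces, and whose closures contain no other zeros of $\sigma$.

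Fix a compactly supported Thom form $\Phi$ for $\bE\to\Mbar$, independent of $d$. For small $\epsilon>0$, the localized Euler number at $Z_a$ is $\int_{O_a}(\sigma/\epsilon)^*\Phi$. The sum of their absolute values is therefore at most a sum of $O(d^{k-c})$ integrals
$$
\int_{\Sigma_\rho}\big|(\sigma_\rho/\epsilon)^*\Phi\big|.
$$
Each integral is bounded by a constant times the $2D$-dimensional volume of the part of the graph of $\sigma_\rho/\epsilon$ in a fixed ball. These graphs form a definable family with parameters $(\rho,\epsilon)$. By (O2), the integrals are bounded independently of $\rho$ and $\epsilon$.
\end{proof}

\subsection{All genus curve counts}
Theorem \ref{thm:volume}, Proposition \ref{prop:rigid}, Lemma \ref{lem:birational} and Proposition \ref{prop:virtual} together give the main result.

\begin{theorem}[All genus asymptotic enumerativity]\label{thm:main}
Let $G\subset SU(V)$ be a finite group acting linearly on an abelian 3-fold $A=V/\Lambda$. Let $2g-2+n>0$, and let $h_1,\ldots,h_n\in G$ have age one, with $h_1$ isolated. There is $c>0$ such that $N^{\GW}(d)$ and $N^\rig(d)$ are both equal to
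$$
(-1)^{g-1+n}\loc\cdot\kappa\cdot\frac{(2\pi d)^k}{k!}+O(d^{k-c}).
$$
If $2g+n\geq5$, the same formula holds for the number of rigid maps which are birational onto their images. If $\loc\neq0$, the domains of the rigid maps equidistribute in $\cM$ with respect to $\mu$.
\end{theorem}

Now let $G$ be abelian. Let $\check F_g(\tau)$ be the genus $g$ Eynard-Orantin free energy of the mirror curve of $\cX$. We write it in the flat coordinates $\tau_h$ of \cite{FLZ1,FLZ2}, which are indexed by the elements of age one. The closed sector of the remodeling theorem \cite[Theorems 7.6, 7.9 and 7.10]{FLZ2} states that, for $n\geq1$ and $2g-2+n>0$, the $n$-th derivatives of $\check F_g$ and of the Gromov-Witten potential agree up to sign. Theorem \ref{thm:volume} removes the sign.

\begin{corollary}\label{cor:mirror}
If $G$ is abelian in Theorem \ref{thm:main}, then
$$
\lim_{d\to\infty}\frac{k!\,N^\rig(d)}{\kappa\,(2\pi d)^k}
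=\left|\frac{\partial^n\check F_g}{\partial\tau_{h_1}\cdots\partial\tau_{h_n}}(0)\right|.
$$
\end{corollary}

\begin{example}
Let $E$ be the elliptic curve with an automorphism of order three, let $A=E^3$, and let $G=\mu_3$ act by scalars. Blowing up the 27 singular points of $A/G$ gives a smooth, simply connected, rigid Calabi-Yau 3-fold $Z$ \cite{Be}. There is one element $h$ of age one. Let $n\geq6$ be divisible by three. Then
$$
k=6g-6+3n,\qquad\kappa=27^{n/2}\,\vol(A)^{2-2g-n}.
$$

Near a point over $x_j$, an equivariant map has the form $f(z)=f(0)+az+O(z^4)$. If $f$ is rigid, then $a\neq0$, since otherwise $\cN_{df}$ would have torsion. So the induced map $C\to Z$ meets the exceptional planes transversally, at exactly the $n$ marked points. Small deformations of $C\to Z$ keep this property and come from twisted maps. Hence $C\to Z$ is isolated.

After forgetting the labeling, the number of these curves of geometric genus $g$ and area at most $d$ is asymptotic to
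$$
\frac{|\langle\one_h^n\rangle_g^{[\bC^3/\mu_3]}|}{n!}\cdot\frac{27^{n/2}}{\vol(A)^{2g-2+n}}\cdot\frac{(2\pi d)^{6g-6+3n}}{(6g-6+3n)!}.
$$
By Proposition \ref{prop:positive}, the constant is nonzero for every $g$, and the normalizations of these curves are dense in $\cM_{g,n}$ for the classical topology. For rational curves with $n=6$, the invariant $-1/27$ gives
$$
\frac{81}{80}\cdot\frac{(2\pi d)^{12}}{12!\,\vol(A)^4}.
$$
\end{example}

\begin{example}
Let $A$ be the Jacobian of the Klein quartic, on which $G=\mu_7$ acts with weights $(1,2,4)$. All three elements of age one are isolated, and $\kappa=7^{n/2}\vol(A)^{2-2g-n}$. Suppose that $n\geq8$ and $h_1\cdots h_n=1$. Each sum $\sum_jc_i(h_j)$ is then an integer greater than one. By Proposition \ref{prop:positive}, the main term in Theorem \ref{thm:main} is nonzero in every genus.
\end{example}

\end{document}
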